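\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\F{\mathcal F}\def\cE{\mathcal E}\def\cC{\mathcal C}\def\bQ{\mathbf Q}
\def\d{\mathrm d}\def\e{\mathrm e}\def\eps{\varepsilon}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\bf Thick Points and Cover Times of\\ Operator-Self-Similar Gaussian Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
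\noindent
Operator-self-similar Gaussian random fields from $\R^d$ to $\R^m$ with stationary increments are considered in the critical case, where the two scaling exponents have the same trace. We determine, with explicit constants, the largest occupation measure of a small ellipsoid, the Hausdorff dimension of the thick points, and the time needed to cover a torus. For planar Brownian motion these are theorems of Dembo, Peres, Rosen and Zeitouni. Our proofs use neither the Markov property nor local nondeterminism. They apply to fractional Brownian motion of index $d/m$, to the random string in $\R^6$, and to the critical harmonizable Gaussian fields of Li and Xiao.
\end{abstract}

\section{Introduction}

A random field $X=\{X(t),t\in\R^d\}$ with values in $\R^m$ is operator-self-similar with exponents $(E,D)$ if
\begin{equation}\label{oss}
\{X(r^Et),\,t\in\R^d\}\stackrel{d}{=}\{r^DX(t),\,t\in\R^d\}\qquad\text{for all }r>0.
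\end{equation}
Here $E$ and $D$ are matrices whose eigenvalues have positive real parts, and $r^E=\exp(E\log r)$. Scaling of the parameter by a matrix was introduced by Bierm\'e, Meerschaert and Scheffler \cite{BMS}. The general notion is due to Li and Xiao \cite{LX}, who characterized the scaling operators and constructed Gaussian and stable examples with stationary increments. They asked how exactly the fractal properties of these fields depend on the eigenvalues of $E$ and $D$. For the Gaussian examples, the Hausdorff dimensions of the range and the graph were found by S\"onmez \cite{Son}.

The finer structure of the range is most delicate in the \emph{critical case} $\tr E=\tr D$, where the two scalings in \eqref{oss} change volume by the same factor. The model example is planar Brownian motion. Let $\mu$ be its occupation measure up to time one, and let $B(x,\eps)$ be the disc with center $x$ and radius $\eps$. Settling a conjecture of Perkins and Taylor, Dembo, Peres, Rosen and Zeitouni \cite{DPRZ1} proved that almost surely
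\begin{equation}\label{bm1}
\lim_{\eps\to0}\sup_x\frac{\mu(B(x,\eps))}{\eps^2\log^2\eps}=2,\qquad
\dim\Big\{x:\lim_{\eps\to0}\frac{\mu(B(x,\eps))}{\eps^2\log^2\eps}=a\Big\}=2-a
\end{equation}
for $0<a<2$. In \cite{DPRZ2} they showed that the time $\cC_\eps$ needed to come within distance $\eps$ of every point of the unit torus satisfies
\begin{equation}\label{bm2}
\lim_{\eps\to0}\cC_\eps/\log^2\eps=2/\pi .
\end{equation}

The proofs of \eqref{bm1} and \eqref{bm2} count excursions between concentric circles and depend on the strong Markov property. So do the refinements in \cite{AHS,BK,Jego} and the extension to the Cauchy process in \cite{Dav}. This method is not available for other critical Gaussian fields, such as fractional Brownian motion of index $1/3$ in $\R^3$ or L\'evy's Brownian motion from $\R^2$ to $\R^4$. What is known about them concerns fixed or typical points. K\^ono \cite{Kono} and Kasahara and Kosugi \cite{KK} obtained limit laws for occupation times of one-parameter fractional Brownian motion. Polarity of points was proved by Talagrand \cite{Tal} for fractional Brownian motion and by Mueller and Tribe \cite{MT} for the random string. Wider classes were treated by Dalang, Mueller and Xiao \cite{DMX} and by Hakiki, Lee and Xiao \cite{HLX}. To our knowledge, neither \eqref{bm1} nor \eqref{bm2} has been extended to any of these fields.

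The purpose of this paper is to show that \eqref{bm1} and \eqref{bm2} hold for a general class of critical Gaussian fields. The law of the field enters only through one explicit constant $\kappa$, and the dimension of the thick points is a piecewise linear function determined by the real parts of the eigenvalues of $D$.

In place of excursions, we reveal the field one scale at a time. The conditional occupation density $L_s(x)$, given the scales up to $s$, is a continuous martingale in $s$. Our key result, Proposition \ref{key}, says that
\[
\d\la L(x)\ra_s\approx\kappa L_s(x)\,\d s
\]
whenever $L_s(x)$ is large, and that this remains true after conditioning $x$ to be exceptional by an exponential change of measure. It is a substitute for the Ray--Knight theorem.

Several other ingredients are borrowed. The idea of treating the square root of the occupation density as a log-correlated field comes from the Brownian theory; see Belius and Kistler \cite{BK} and Jego \cite{Jego}. The random measures in our lower bounds are modeled on Kahane's multiplicative chaos \cite{Kah}, with a truncation like that in \cite{Ber} and the rooted measure of Kahane and Peyri\`ere \cite{KP}. Lemma \ref{hole} adapts Talagrand's idea \cite{Tal} of finding, for most parameter values, one scale at which the occupation measure is large.

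The paper is organized as follows. Section 2 states the results and gives examples. Section 3 studies the martingale $L_s(x)$. Thick points are treated in Section 4 and cover times in Section 5.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $A^*$ for the adjoint of $A$, $\vol$ for Lebesgue measure, and $\dim$ for Hausdorff dimension in the Euclidean metric. Cubes are closed and parallel to the axes. The letters $c$ and $C$ stand for positive finite constants whose values may change from line to line.

\section{Main results}

Let $d,m\ge1$. Let $a_1>0$ be the smallest real part of an eigenvalue of $E$, and let $0<h_1\le\dots\le h_m$ be the real parts of the eigenvalues of $D$, repeated according to multiplicity. Throughout, $X$ is a continuous centered Gaussian field which is proper, that is, $\Cov X(t)$ is invertible for $t\ne0$. We make three assumptions.

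\begin{itemize}
\item[(A1)] The covariance of $X$ is
\[
\E\,X(t)X(t')^*=\int_{\R^d}(\e^{i\la t,y\ra}-1)(\e^{-i\la t',y\ra}-1)f(y)\,\d y,
\]
where $f$ is continuous on $\R^d\setminus\{0\}$, takes nonnegative definite Hermitian values, and satisfies $f(-y)=\overline{f(y)}$ and
\begin{equation}\label{fscale}
f(r^{E^*}y)=r^{-\tr E}\,r^{-D}f(y)\,r^{-D^*},\qquad r>0 .
\end{equation}
\item[(A2)] $h_m<a_1$.
\item[(A3)] $\tr E=\tr D=:q$.
\end{itemize}
Under (A1), $X$ has stationary increments and satisfies \eqref{oss}. Condition (A2) is the one imposed in \cite[Theorem 2.6]{LX}, and (A3) is criticality.

We recall the polar coordinates of \cite[Section 2]{BMS}. There is an even continuous function $\tau$ on $\R^d$, positive away from $0$, with $\tau(r^Et)=r\tau(t)$. The set $\{\tau=1\}$ is compact and carries a finite measure $\sigma$ such that Lebesgue measure equals $r^{q-1}\d r\,\sigma(\d l)$ in the coordinates $t=r^El$. Define
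\begin{equation}\label{kappa}
\kappa=\int_{\{\tau=1\}}\frac{\sigma(\d l)}{\sqrt{\det(2\pi\Cov X(l))}}
=\int_{1\le\tau(t)\le \e}\frac{\d t}{\sqrt{\det(2\pi\Cov X(t))}}\in(0,\infty).
\end{equation}

Fix a symmetric convex body $B\subset\R^m$, for instance the unit ball, and put
\[
\ell(x,r)=\frac{\vol\{t\in[0,1]^d:X(t)\in x+r^DB\}}{\vol(r^DB)} .
\]
The first theorem gives the largest value of this occupation density.

\begin{thm}\label{T1}
Under {\rm(A1)--(A3)}, almost surely
\[
\lim_{r\to0}\ \sup_{x\in\R^m}\frac{\ell(x,r)}{\log^2r}=\frac{\kappa q}2 .
\]
\end{thm}

The second theorem gives the size of the set of points of each thickness. Let
\begin{equation}\label{beta}
\beta(\theta)=\min_{1\le k\le m}\frac{q-\theta+\sum_{i=1}^k(h_k-h_i)}{h_k},\qquad 0<\theta<q .
\end{equation}

\begin{thm}\label{T2}
Under {\rm(A1)--(A3)}, for every $\theta\in(0,q)$, almost surely
\[
\dim\Big\{x:\lim_{r\to0}\frac{\ell(x,r)}{\log^2r}=\frac{\kappa\theta}2\Big\}
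=\dim\Big\{x:\limsup_{r\to0}\frac{\ell(x,r)}{\log^2r}\ge\frac{\kappa\theta}2\Big\}=\beta(\theta).
\]
\end{thm}

Next we project $X$ to the torus $\R^m/\Z^m$. Time is measured by the volume of the parameter cube, so the cover time is
\[
\cC(r)=\inf\big\{T>0:\ X([0,T^{1/d}]^d)+r^DB+\Z^m=\R^m\big\}.
\]

\begin{thm}\label{T3}
Under {\rm(A1)--(A3)}, almost surely
\[
\lim_{r\to0}\frac{\cC(r)}{\log^2r}=\frac{\kappa q}2 .
\]
\end{thm}

\begin{rem}
The harmonizable field $\widetilde X_\psi$ of \cite[Theorem 2.6]{LX} with $\alpha=2$ is proper and satisfies (A1) and (A2). Its spectral density is $f_0(y)+f_0(-y)$, where $f_0=\psi^{-\tr E}\psi^{-D}\psi^{-D^*}$. Thus the theorems hold for all these fields when $\tr E=\tr D$. The coordinates may be dependent, and the exponents may have complex eigenvalues and Jordan blocks. Another example is the stationary pinned string of \cite{MT} in $\R^6$. For it, $E={\rm diag}(4,2)$, $D=I$, and $f(y)$ is a multiple of $(y_1^2+y_2^4)^{-1}I$.
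\end{rem}

For fractional Brownian motion the constants are elementary. Let $\omega_k$ be the volume of the unit ball of $\R^k$.

\begin{cor}
Let $m>d$, and let the coordinates of $X$ be independent fractional Brownian motions on $\R^d$ with variance $|t|^{2H}$, where $H=d/m$. Let $\mu$ be the occupation measure of $X$ on $[0,1]^d$, and let $\cC_\eps$ be the cover time of $\R^m/\Z^m$ by Euclidean balls of radius $\eps$. Put $c_{d,m}=\frac12m^2\omega_d(2\pi)^{-m/2}$. Then almost surely
\[
\lim_{\eps\to0}\frac{\cC_\eps}{\log^2\eps}=c_{d,m},\qquad
\lim_{\eps\to0}\sup_x\frac{\mu(B(x,\eps))}{\eps^m\log^2\eps}=\omega_mc_{d,m}.
\]
For $0<a<\omega_mc_{d,m}$, the set of $x$ with $\mu(B(x,\eps))\sim a\eps^m\log^2\eps$ almost surely has dimension $m\big(1-a/(\omega_mc_{d,m})\big)$.
\end{cor}

This follows by taking $E=I$, $D=HI$ and $\eps=r^H$, so that $q=d$ and $\kappa=d\,\omega_d(2\pi)^{-m/2}$. Since $c_{1,2}=2/\pi$, the case $d=1$, $m=2$ is \eqref{bm1} and \eqref{bm2}.

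\section{The occupation martingale and its quadratic variation}

By (A2),
\begin{equation}\label{norms}
\|\e^{-wD}\|+\|\e^{-wE}\|+\|\e^{wD}\|\,\|\e^{-wE}\|\le C\e^{-cw},\qquad w\ge0 .
\end{equation}

We first decompose $X$ into scales. Choose an even continuous function $\rho\ge0$ with compact support in $\R^d\setminus\{0\}$ such that $\int_\R\rho(\e^{-uE^*}y)\,\d u=1$ for $y\ne0$. A suitable function of the radial part of $y$ under $E^*$ will do. The matrix functions
\[
k(t)=(2\pi)^{-d/2}\int\e^{i\la t,y\ra}(\rho f)^{1/2}(y)\,\d y,\qquad
K(t)=\int\e^{i\la t,y\ra}(\rho f)(y)\,\d y
\]
are real and smooth, and convolution with either is bounded on $L^2$. Let $W$ be an $\R^m$-valued white noise on $\R\times\R^d$, and let $\F_s$ be generated by its restriction to $(-\infty,s]\times\R^d$. The noise $Z(\d u,t)=\int k(t-t')W(\d u,\d t')$ is white in $u$ and has spatial covariance $K$. For $0\le s\le\infty$ put
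\[
X_s(t)=\int_{-\infty}^0\e^{-uD}\big[Z(\d u,\e^{uE}t)-Z(\d u,0)\big]+\int_0^s\e^{-uD}Z(\d u,\e^{uE}t).
\]
The integrals converge by \eqref{norms}, and we take continuous versions. By \eqref{fscale} and the choice of $\rho$, the field $X_\infty-X_\infty(0)$ has spectral density $f$, and hence the law of $X$. Our theorems are not affected by adding a random constant vector to the field, so we prove them for $X_\infty$.

The rescaled coarse and fine parts of the field are
\[
\xi_s(t)=\e^{sD}X_s(\e^{-sE}t),\qquad R_s(t)=\e^{sD}(X_\infty-X_s)(\e^{-sE}t).
\]
The field $\xi_s$ is smooth and $\F_s$-measurable, and $R_s$ is independent of $\F_s$. The invariance properties of white noise give, for all $s\ge0$ and $t\in\R^d$,
\begin{equation}\label{stat}
\big(\xi_s(t+\cdot)-\xi_s(t),\ R_s(t+\cdot)\big)\stackrel d=(X_0,R_0).
\end{equation}
The matrix $\Theta=\Cov R_0(0)=\int_0^\infty\e^{-uD}K(0)\e^{-uD^*}\d u$ is invertible. Indeed, if $a^*\Theta a=0$, then $a^*\e^{-uD}K(0)\e^{-uD^*}a=0$ for $u\ge0$, and by analyticity for all real $u$. Then $\la a,X\ra\equiv0$, so $a=0$. Let $p$ be the density of $N(0,\Theta)$.

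In the rest of this section $\Lambda$ is either $\{0\}$ or $\Z^m$, $n$ is a large integer, and $U\subset\R^d$ is a cube with $1\le\vol(U)\le n^{5/2}$. We write $U^+$ for the concentric cube whose side is longer by $2$, and we put $U_s=\e^{sE}U$ and $U_s^+=\e^{sE}U^+$. \emph{All estimates are uniform in $U$ and in the point $x\in\R^m$.}

For $z\in\Lambda$ write $y_z(t)=\xi_s(t)-\e^{sD}(x+z)$. The occupation martingale is
\begin{equation}\label{L}
L_s(x)=\int_U\sum_{z\in\Lambda}\e^{qs}p\big(\e^{sD}(X_s(t)-x-z)\big)\,\d t=\int_{U_s}\sum_{z\in\Lambda}p(y_z(t))\,\d t .
\end{equation}
By (A3), the summand in the middle expression is the conditional density of $X_\infty(t)$ at $x+z$ given $\F_s$. So $L_s(x)$ is a positive continuous martingale, and
\begin{equation}\label{mu}
\E[\mu(A)\mid\F_s]=\int_AL_s(x)\,\d x,\qquad\text{where }\ \mu(A)=\int_U\sum_{z\in\Lambda}\mathbf 1_A(X_\infty(t)-z)\,\d t .
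\end{equation}
It\^o's formula and the stochastic Fubini theorem give
\[
\d L_s(x)=\int g^x_s(t)^*Z(\d s,t)\,\d t,\qquad g_s^x(t)=\mathbf 1_{U_s}(t)\sum_z\nabla p(y_z(t)).
\]
Hence $\d\la L(x)\ra_s=\Gamma_s(x)\,\d s$, where
\begin{equation}\label{Gamma}
\Gamma_s(x)=\iint g_s^x(t+h)^*K(h)\,g_s^x(t)\,\d t\,\d h .
\end{equation}
We often omit $x$ from the notation.

By \eqref{norms}, the points of $\e^{sD}\Lambda$ are separated by at least $c\e^{cs}$. Therefore, for each fixed $j$, the sum $\sum_z(1+|y_z|)^jp(y_z)$ is bounded, and
\begin{equation}\label{sums}
\Big(\sum_z(1+|y_z|)^jp(y_z)\Big)^2\le C\sum_zp(y_z),\qquad
\sum_{z:\,|y_z|>n}(1+|y_z|)^jp(y_z)\le\e^{-cn^2}.
\end{equation}
Also $p(y')/p(y)=1+O(1/n)$ if $|y|\le n$ and $|y-y'|\le n^{-2}$. This gives the following stability property.
\begin{itemize}
\item[(S)] If the argument of $p$ is moved by at most $n^{-2}$, an integral of $\sum_zp(y_z(t))$ over a set of volume at most $\e^{Cn}$ changes by a factor $1+O(1/n)$ and an additive term $O(\e^{-cn^2})$. In particular, if $s\le2n$ and $|\e^{sD}(x-x')|\le n^{-2}$, then
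\[
L_s(x')=(1+O(1/n))L_s(x)+O(\e^{-cn^2}).
\]
\end{itemize}

Put $\tilde p=|\nabla p|^2/p$ and
\[
\pi_s(A)=\sup_{y\in\R^m}\int_A\sum_z\tilde p\big(y-\e^{sD}(x+z)\big)\,\d x .
\]
If $A$ lies in a unit cube, its translates by $\Lambda$ are disjoint up to null sets, and so
\begin{equation}\label{pi}
\pi_s(A)\le C\min\{\vol(A),\e^{-qs}\}.
\end{equation}

\begin{lem}\label{bracket}
{\rm(i)} We have $\Gamma_s\le C\|g_s\|_{L^2}^2\le CL_s$. This remains true if $U$ is any bounded Borel set.

{\rm(ii)} Let $A$ be a bounded Borel set. Let $w_s(x)$ be jointly measurable and predictable, with $w_s(x)^2L_s(x)$ bounded on bounded intervals of $s$. Then the martingale $H_s=\int_A\int_0^sw_u(x)\,\d L_u(x)\,\d x$ satisfies
\[
\d\la H\ra_s\le C\pi_s(A)\int_Aw_s(x)^2L_s(x)\,\d x\ \d s .
\]
\end{lem}

\begin{proof}
Part (i) follows from \eqref{sums}, because convolution with $K$ is bounded on $L^2$. For the same reason, the density of $\la H\ra$ is at most $C\|\int_Aw_s(x)g_s^x\,\d x\|_{L^2}^2$. By the Cauchy--Schwarz inequality,
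\[
\Big|\int_Aw_s(x)\sum_z\nabla p(y_z(t))\,\d x\Big|^2\le\pi_s(A)\int_Aw_s(x)^2\sum_zp(y_z(t))\,\d x .
\]
Integration over $t\in U_s$ gives (ii).
\end{proof}

We will use repeatedly the exponential inequality for a continuous martingale $Y$ started at $0$: the probability that $|Y_s|\ge a$ and $\la Y\ra_s\le b$ for some $s$ is at most $2\exp(-a^2/2b)$.

\begin{lem}\label{dev}
Let $H\ge0$ and $J$ be continuous martingales on $[u_0,u_1]$, where $u_1\le\infty$. Suppose that $\d\la H\ra_u+\d\la J\ra_u\le a(u)H_u\,\d u$ for a deterministic function $a\ge0$ with integral at most $V$. Then, for $0<\delta<1$ and $\lambda>0$,
\[
\P\Big(\sup_u|H_u-H_{u_0}|\vee|J_u-J_{u_0}|>\delta(H_{u_0}+\lambda)\ \Big|\ \F_{u_0}\Big)\le4\exp\Big(-\frac{\delta^2\lambda}{4V}\Big).
\]
\end{lem}

\begin{proof}
Stop when one of the two deviations reaches $\delta(H_{u_0}+\lambda)$. Until then $H\le2(H_{u_0}+\lambda)$, so both brackets have increased by at most $2(H_{u_0}+\lambda)V$. Now apply the exponential inequality.
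\end{proof}

Let $L^+$ be defined by \eqref{L} with $U^+$ in place of $U$.

\begin{lem}\label{crude}
For each $s\le2n$ and each $x$, with probability at least $1-\e^{-cn^2}$,
\begin{equation}\label{apriori}
\sup_{U_s^+}\|\nabla\xi_s\|\le n,\qquad L_s^+(x)\le n^3,\qquad \sup_{U_s^+}|R_s|\le n .
\end{equation}
\end{lem}

\begin{proof}
The set $U_s^+$ is covered by $\e^{Cn}$ unit cubes. By \eqref{stat} and Fernique's theorem, the suprema of $\|\nabla\xi_s\|$ and $|R_s|$ over a unit cube have uniformly Gaussian tails. For the middle bound, note that $L_0^+\le Cn^{5/2}$ and apply Lemma \ref{dev} with $\delta=1/2$, $\lambda=n^3$ and $V=Cn$.
\end{proof}

The constant $\kappa$ enters through a second moment.

\begin{lem}\label{seed}
Let $\Lambda=\{0\}$ and $U=[-\frac12,\frac12]^d$. Then $\E\int L_s(x)^2\d x\sim\kappa s$ as $s\to\infty$. Moreover, for all large $s$,
\begin{gather}
\int\P\big(L_s(x)\ge\kappa s/4\big)\,\d x\ge c/s,\label{seed1}\\
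\P\Big(\int_{\e^{sE}[-1,1]^d}p\big(X_0(h)-R_0(0)\big)\,\d h\ge\kappa s/4\Big)\ge c .\label{seed2}
\end{gather}
\end{lem}

\begin{proof}
Write $m_j(s)=\E\int L_s(x)^j\d x$, so that $m_1=1$. By \eqref{L} and \eqref{stat},
\[
m_2(s)=\int\vol\big(U\cap(U-\e^{-sE}h)\big)\Phi(h)\,\d h,\qquad
\Phi(h)=\det\big(2\pi(\Cov X_0(h)+2\Theta)\big)^{-1/2}.
\]
Both $\Phi$ and $\Cov X(h)-\Cov X_0(h)$ are bounded. Since $\det\e^{uD}=\e^{qu}$, it follows from \eqref{oss} that
\[
\e^{qu}\Phi(\e^{uE}l)\to\det(2\pi\Cov X(l))^{-1/2}\qquad(u\to\infty)
\]
uniformly on $\{\tau=1\}$. In the coordinates $h=\e^{uE}l$ we have $\d h=\e^{qu}\d u\,\sigma(\d l)$. The volume factor tends to $1$ as $u-s\to-\infty$ and vanishes when $u-s>C$. Hence $m_2(s)\sim\kappa s$.

It\^o's formula and Lemma \ref{bracket}(i) give $m_3(s)\le C+C\int_0^sm_2(u)\,\d u\le Cs^2$. Under the probability measure $L_s(x)\,\d x\,\d\P$, the variable $L_s(x)$ has mean $m_2(s)$ and second moment $m_3(s)$. By the Paley--Zygmund inequality,
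\[
\E\int L_s(x)\mathbf 1_{\{L_s(x)\ge\kappa s/4\}}\,\d x\ge c .
\]
The Cauchy--Schwarz inequality now yields \eqref{seed1}. By \eqref{mu}, the left side also equals $\int_U\P(L_s(X_\infty(t))\ge\kappa s/4)\,\d t$. Since $U-t\subset[-1,1]^d$, \eqref{stat} shows that $L_s(X_\infty(t))$ is stochastically smaller than the integral in \eqref{seed2}. This proves \eqref{seed2}.
\end{proof}

We come to the main estimate. Given $\delta>0$ and $\nu\in(0,2)$, call the scale $s$ \emph{bad} if
\[
|\Gamma_s(x)-\kappa L_s(x)|>\delta\big(L_s(x)+n^\nu\big).
\]

\begin{prop}\label{key}
Let $\Q$ have density $\exp(N_{2n}-\frac12\la N\ra_{2n})$ with respect to $\P$, where $N$ is a continuous martingale with $N_0=0$ and $\d\la N\ra_s\le2q\,\d s$. There is an $n_0(\delta,\nu)$, not depending on $N$, such that for $n\ge n_0$ and $\log^2n\le s\le2n$,
\[
\Q(s\text{ is bad})\le\exp(-n^\nu/\log^3n).
\]
\end{prop}

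\begin{proof}
Put $v=\log^2n$. The proof has four parts.

(i) \emph{Truncation of the kernel.} Fix $\eps>0$. Multiplying $K$ by a wide smooth cutoff mollifies $\rho f$, which is uniformly continuous. So there is a real smooth kernel $K^\eps$, supported in some ball $\{|h|\le M\}$, such that convolution with $K-K^\eps$ has norm at most $\eps$ on $L^2$. Define $\Gamma^\eps$ by \eqref{Gamma} with $K^\eps$ in place of $K$. By Lemma \ref{bracket}(i),
\begin{equation}\label{trunc}
|\Gamma_s-\Gamma_s^\eps|\le C_0\eps L_s,
\end{equation}
where $C_0$ does not depend on $\eps$. Set
\[
b_h(y,\eta)=-\nabla p(y+\eta)^*K^\eps(h)\Theta^{-1}y,\qquad
\kappa^\eps=\int\E\,b_h\big(-R_0(0),X_0(h)\big)\,\d h .
\]
Then $p(y)b_h(y,\eta)=\nabla p(y+\eta)^*K^\eps(h)\nabla p(y)$. In the setting of Lemma \ref{seed}, integration in $x$ gives
\[
\E\int\Gamma_s^\eps(x)\,\d x=\int\vol\big(U\cap(U-\e^{-sE}h)\big)\,\E\,b_h\big(-R_0(0),X_0(h)\big)\,\d h\longrightarrow\kappa^\eps
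\]
as $s\to\infty$. On the other hand, $\int_0^s\E\int\Gamma_u(x)\,\d x\,\d u=m_2(s)-m_2(0)\sim\kappa s$. Together with \eqref{trunc} and $m_1=1$, this shows that
\begin{equation}\label{keps}
|\kappa^\eps-\kappa|\le C_0\eps .
\end{equation}
We now return to general $U$ and $\Lambda$, fix $s\in[v,2n]$, and allow constants to depend on $\eps$.

(ii) \emph{Reduction to a local functional.} Let $\Omega_0\in\F_s$ be the event that the first two bounds in \eqref{apriori} hold at the scales $s-v$ and $s$. Put
\[
J=\int\d h\int_{U_s}\sum_zp(y_z(t))\,b_h\big(y_z(t),\xi_s(t+h)-\xi_s(t)\big)\,\d t .
\]
There are two differences between $\Gamma_s^\eps$ and $J$. First, $\Gamma_s^\eps$ contains products of $\nabla p(y_z(t))$ and $\nabla p(y_{z'}(t+h))$ with $z\ne z'$. On $\Omega_0$ these two arguments differ by at least $c\e^{cv}-Mn>2n$. So one of them has norm larger than $n$, and by \eqref{sums} the total contribution is $O(\e^{-cn^2})$.

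Second, $J$ contains pairs with $t\in U_s$ and $t+h\notin U_s$. Both points are then within distance $M$ of $\partial U_s$. Let $L^\partial$ be the martingale \eqref{L} with $U$ replaced by the fixed set $U^\partial=\{t:{\rm dist}(\e^{sE}t,\partial U_s)\le M\}$. Since $|\nabla p|^2\le Cp$, we obtain
\begin{equation}\label{red}
|\Gamma_s^\eps-J|\le CL_s^\partial+1\qquad\text{on }\Omega_0 .
\end{equation}

The set $\e^{(s-v)E}U^\partial$ lies within distance $C\e^{-cv}$ of the $2d$ faces of $U_{s-v}$. Tile $\R^d$ by cubes of side $n^{-4}$. The tiles that meet this set are contained in $U_{s-v}^+$, and the set fills a fraction at most $Cn^4\e^{-cv}$ of each. On $\Omega_0$, the field $\xi_{s-v}$ varies by at most $n^{-2}$ on such a tile. Thus (S) gives
\begin{equation}\label{bdry}
L_{s-v}^\partial\le Cn^4\e^{-cv}L^+_{s-v}+C\e^{-cn^2}\le1\qquad\text{on }\Omega_0 .
\end{equation}

(iii) \emph{The martingale $J_u=\E[J\mid\F_u]$, $s-v\le u\le s$.} Write $w=s-u$. Fix $t_0\in U$, $z\in\Lambda$ and $|h|\le M$, and put $t_u=\e^{uE}t_0$ and
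\[
y^u=\xi_u(t_u)-\e^{uD}(x+z),\qquad
\eta^u=\e^{wD}\big[\xi_u(t_u+\e^{-wE}h)-\xi_u(t_u)\big].
\]
The martingale part of $\d y^u$ is $Z(\d u,t_u)$. The process $\eta^u$ equals $\e^{sD}[X_u(t_0+\e^{-sE}h)-X_u(t_0)]$, so it is a Gaussian martingale with
\begin{equation}\label{deta}
\d\eta^u=\e^{wD}\big[Z(\d u,t_u+\e^{-wE}h)-Z(\d u,t_u)\big].
\end{equation}
The vectors $(-R_s(t_s),\eta^s-\eta^u)$ and $R_u(t_u)$ are jointly Gaussian and independent of $\F_u$. Regress the first on the second:
\[
(-R_s(t_s),\ \eta^s-\eta^u)=-A_wR_u(t_u)+G_w,
\]
where $G_w$ is independent of $R_u(t_u)$. The covariances of the two components with $R_u(t_u)$ are
\[
-\Theta\e^{-wD^*}\qquad\text{and}\qquad\int_0^w\e^{aD}\big[K(\e^{-aE}h)-K(0)\big]\e^{-(w-a)D^*}\d a .
\]
Hence $\|A_w\|\le C\e^{-cw}$ by \eqref{norms}. Also $\E|\eta^u|^2\le C\e^{-cw}$. By \eqref{stat}, the covariance of $G_w$ is therefore bounded, and as $w\to\infty$ it converges to that of $(-R_0(0),X_0(h))$, uniformly in $|h|\le M$. Define
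\[
F_{w,h}(y,\eta)=\E\,b_h\big(A_wy+(0,\eta)+G_w\big).
\]
Then
\begin{equation}\label{palm}
\E\big[\e^{qs}p(y^s)b_h(y^s,\eta^s)\mid\F_u\big]=\e^{qu}p(y^u)F_{w,h}(y^u,\eta^u).
\end{equation}
Indeed, both sides are continuous in $x$, and integrating either side against a test function $\varphi(x+z)$ gives $\E[\varphi(X_\infty(t_0))\,b_h(-R_s(t_s),\eta^s)\mid\F_u]$. Consequently
\begin{equation}\label{Ju}
J_u=\int_{|h|\le M}\d h\int_{U_u}\sum_zp(y^u)F_{w,h}(y^u,\eta^u)\,\d t_u .
\end{equation}

The function $b_h$ and each of its derivatives are bounded by $C(1+|y|)$, uniformly in $\eta$. The same is then true of $F_{w,h}$, uniformly in $w$. Apply It\^o's formula to the martingale \eqref{palm}, and sum and integrate as in \eqref{Ju}. For each $h$, the contribution to $\d J_u$ has the form
\[
\int_{U_u}\Big(\varphi_1(t)^*Z(\d u,t)+\varphi_2(t)^*\e^{wD}\big[Z(\d u,t+\e^{-wE}h)-Z(\d u,t)\big]\Big)\d t,
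\]
where $|\varphi_1|+|\varphi_2|\le C\sum_z(1+|y^u|)^2p(y^u)$. By \eqref{sums}, $\|\varphi_i\|_{L^2(U_u)}^2\le CL_u$. The second noise is obtained from $W$ by a constant multiple of the Fourier multiplier
\[
y\mapsto\big(\e^{i\la\e^{-wE}h,y\ra}-1\big)\,\e^{wD}(\rho f)^{1/2}(y).
\]
This multiplier is bounded uniformly in $w$, by \eqref{norms} and the compact support of $\rho$. Integrating over $h$ with Minkowski's inequality, we get
\begin{equation}\label{Jbr}
\d\la J\ra_u\le CL_u\,\d u .
\end{equation}

Finally take $u=s-v$. On $\Omega_0$ we have $|\eta^u|\le Cn\e^{-cv}=o(1)$. For the terms of \eqref{Ju} with $|y^u|\le n$ we also have $A_vy^u=o(1)$, and hence, uniformly,
\[
F_{v,h}(y^u,\eta^u)=\E\,b_h(-R_0(0),X_0(h))+o(1).
\]
The other terms are negligible by \eqref{sums}. Thus
\begin{equation}\label{Jstart}
J_{s-v}=(\kappa^\eps+o(1))L_{s-v}+o(1)\qquad\text{on }\Omega_0 .
\end{equation}

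(iv) \emph{Conclusion.} Apply Lemma \ref{dev} on $[s-v,s]$ to the pair $(L,J)$ and to $L^\partial$, with $\lambda=n^\nu$ and with $(\log n)^{-1/4}$ in place of $\delta$. This is allowed by \eqref{Jbr} and Lemma \ref{bracket}(i). The union $\Omega_1$ of the two exceptional events satisfies
\[
\P(\Omega_1\mid\F_{s-v})\le8\exp(-cn^\nu/\log^{5/2}n).
\]
On $\Omega_0\setminus\Omega_1$, \eqref{red}, \eqref{bdry} and \eqref{Jstart} give $\Gamma_s^\eps=\kappa^\eps L_s+o(L_s+n^\nu)$. If we choose $\eps<\delta/(3C_0)$, then \eqref{trunc} and \eqref{keps} show that $s$ is not bad on this event.

The density process of $\Q$ changes over an interval of length $a$ by a factor whose conditional second moment is at most $\e^{2qa}$. By the Cauchy--Schwarz inequality and Lemma \ref{crude},
\[
\Q(\Omega_0^c)\le\e^{2qn-cn^2},\qquad\Q(\Omega_1)\le3\exp\big(qv-cn^\nu/\log^{5/2}n\big).
\]
The proposition follows.
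\end{proof}

A first consequence is a sharp upper bound for large deviations.

\begin{lem}\label{LD}
For each $b>0$,
\[
\P\Big(\sup_{s\le n}\big|\sqrt{L_s(x)}-\sqrt{L_0(x)}\big|\ge bn\Big)\le\exp\big(-2b^2n/\kappa+o(n)\big).
\]
\end{lem}

\begin{proof}
Use Proposition \ref{key} with $\Q=\P$ and $\nu=3/2$. By Fubini's theorem and Markov's inequality, the bad scales in $[\log^2n,n]$ have total length at most $1$, except with probability $n\exp(-n^{3/2}/\log^3n)$.

The process $\sqrt{L_s+n^{3/2}}$ is within $n^{3/4}$ of $\sqrt{L_s}$. By It\^o's formula and Lemma \ref{bracket}(i), its total drift on $[0,n]$ is $O(n^{1/4})$. Outside the exceptional event, its martingale part has bracket
\[
\int_0^n\frac{\Gamma_s\,\d s}{4(L_s+n^{3/2})}\le\frac{(\kappa+\delta)n}4+C\log^2n .
\]
Apply the exponential inequality and let $\delta\downarrow0$.
\end{proof}

Next we compare the martingale with the occupation measure $\mu$ of \eqref{mu}. Put $\ell_s(x)=\mu(x+\e^{-sD}B)/\vol(\e^{-sD}B)$ and $I_n=[n+\sqrt n,\,n+\sqrt n+2]$. The intervals $I_n$ cover a half-line.

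\begin{lem}\label{compare}
Let $A$ be a unit cube and $\delta>0$. With probability at least $1-\exp(-cn^{3/2})$,
\[
|\ell_s(x)-L_n(x)|\le\delta\big(L_n(x)+n^2\big)\qquad\text{for all }x\in A,\ s\in I_n .
\]
\end{lem}

\begin{proof}
Fix a small $\eps>0$, and consider $A'=x'+(1\pm\eps)\e^{-s'D}B$ with $x'\in A$ and $s'\in I_n$. By \eqref{mu}, the martingale $H_u=\vol(A')^{-1}\int_{A'}L_u(x)\,\d x$ converges to $\mu(A')/\vol(A')$. By Lemma \ref{bracket}(ii) and \eqref{pi},
\[
\d\la H\ra_u\le C\min\{1,\e^{-q(u-s')}\}H_u\,\d u .
\]
Lemma \ref{dev} on $[n,\infty]$, with $V=C\sqrt n$, gives $|H_\infty-H_n|\le\eps(H_n+n^2)$ except with probability $4\exp(-cn^{3/2})$. By (S), $H_n=(1+o(1))L_n(x')+o(1)$.

Take a union bound over $s'$ in a grid of mesh $1/n$ and $x'$ in a grid of mesh $\e^{-Cn}$. If $C$ is large, every set $x+\e^{-sD}B$ in the statement lies between the two sets $A'$ attached to the nearest grid point, and $L_n(x')$ can be replaced by $L_n(x)$ by (S). This gives the assertion with $C\eps$ in place of $\delta$.
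\end{proof}

We close this section with the change of measure used in both lower bounds. Fix a unit cube $A\subset\R^m$, a large number $s_0$, and $\gamma\ne0$ with $\theta:=\gamma^2/2<q$. For $x\in A$ define
\[
N_s(x)=\int_{s_0}^{s\vee s_0}\frac{\d L_u(x)}{\sqrt{\kappa L_u(x)\vee\Gamma_u(x)}},\qquad
\cE_s(x)=\exp\big(\gamma N_s(x)-\theta\la N(x)\ra_s\big),
\]
choosing jointly measurable versions. Note that $\d\la N\ra_s\le\d s$. Let
\[
\zeta_0(x)=\inf\{s\ge s_0:\log\cE_s(x)\ge\theta s+s^{2/3}\},
\]
and let $\zeta(x)\in[s_0,\zeta_0(x)]$ be a jointly measurable family of stopping times. Consider the random measures $M_s(\d x)=\cE_{s\wedge\zeta(x)}(x)\,\d x$ on $A$.

\begin{lem}\label{tilt}
{\rm(i)} For every Borel set $A'\subset A$ and every $s$,
\begin{equation}\label{var}
\Var M_s(A')\le C\vol(A')\int_{s_0}^\infty\e^{\theta u+u^{2/3}}\pi_u(A')\,\d u .
\end{equation}
Almost surely $M_s$ converges weakly to a measure $M$, whose total mass has mean $1$ and variance at most $\e^{-cs_0}$. On $\mathcal B(A)\otimes\F_s$, the probability measure $\bQ(\d x,\d\omega)=M(\d x)\P(\d\omega)$ has density $\cE_{s\wedge\zeta}$ with respect to $\d x\,\d\P$.

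{\rm(ii)} The bound of Proposition \ref{key} holds under $\bQ$, and $\bQ(\zeta=\zeta_0<\infty)\le\exp(-cs_0^{1/3})$.

{\rm(iii)} Let $\phi(a)=a/(2\sqrt{\kappa\vee a})$. Under $\bQ$, for $s_0\le s\le\zeta$,
\begin{equation}\label{sqrt}
\sqrt{L_s}=\sqrt{L_{s_0}}+\gamma\int_{s_0}^s\phi(\Gamma_u/L_u)\,\d u-\int_{s_0}^s\frac{\Gamma_u}{8L_u^{3/2}}\,\d u+Y_s,
\end{equation}
where $Y$ is a continuous martingale with $Y_{s_0}=0$ and $\d\la Y\ra_s\le C\,\d s$. After time $\zeta$, $L$ is a $\bQ$-martingale.
\end{lem}

\begin{proof}
Apply Lemma \ref{bracket}(ii) with $w_u=\gamma\cE_u\mathbf 1_{\{s_0<u\le\zeta\}}/\sqrt{\kappa L_u\vee\Gamma_u}$. The definition of $\zeta_0$ gives
\[
\d\la M(A')\ra_u\le C\pi_u(A')\,\e^{\theta u+u^{2/3}}M_u(A')\,\d u .
\]
Since $\E M_u(A')=\vol(A')$, this proves \eqref{var}. By \eqref{pi} and $\theta<q$, we get $\Var M_s(A)\le\e^{-cs_0}$. Hence $\int\varphi\,\d M_s$ is an $L^2$-bounded martingale for each continuous $\varphi$, and the rest of (i) follows by martingale convergence.

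Up to any finite scale, $\bQ$ is a mixture over $x$ of measures allowed in Proposition \ref{key}, because $\gamma^2<2q$. By Girsanov's theorem, $\widetilde N_s=N_{s\wedge\zeta}-\gamma\la N\ra_{s\wedge\zeta}$ is a $\bQ$-martingale, and $\log\cE_{s\wedge\zeta}\le\gamma\widetilde N_s+\theta s$. If $\zeta=\zeta_0<\infty$, then $\gamma\widetilde N_s\ge s^{2/3}$ for some $s\ge s_0$. The exponential inequality on the intervals $[2^js_0,2^{j+1}s_0]$ proves (ii). Part (iii) follows from It\^o's formula and Girsanov's theorem; before time $\zeta$ the bracket of $Y$ has density $\Gamma_s/(4L_s)$.
\end{proof}

\section{Thick points: Proofs of Theorems \ref{T1} and \ref{T2}}

In this section $\Lambda=\{0\}$. Since the increments are stationary, we may replace $[0,1]^d$ by $U=[-\frac12,\frac12]^d$, and $\ell(x,\e^{-s})$ becomes $\ell_s(x)$. By Lemma \ref{compare} and the Borel--Cantelli lemma, almost surely, for all $x$,
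\begin{equation}\label{same}
\ell_s(x)/s^2\ \text{ and }\ L_n(x)/n^2\ \text{ have the same upper limit and the same lower limit.}
\end{equation}
We will also use that the singular values of $\e^{sD}$ are $\e^{h_is+o(s)}$, $1\le i\le m$, as one sees from the real Jordan form.

\begin{proof}[Proof of Theorem \ref{T2}]
We proceed in four steps.

(1) \emph{The upper bound.} Fix a unit cube $A$. Tile $\R^m$ by translates of $n^{-3}\e^{-nD}[0,1]^m$, which we call cells. At most $\e^{qn+o(n)}$ cells meet $A$. Call a cell $\theta$-heavy if $L_n\ge\kappa\theta n^2/2$ somewhere on it. Since $L_0\le C$, property (S) and Lemma \ref{LD} show that for every $\theta>0$,
\begin{equation}\label{heavy}
\E\,\#\{\theta\text{-heavy cells meeting }A\}\le\e^{(q-\theta)n+o(n)} .
\end{equation}
For each $k$, a cell is covered by $\exp\big(n\sum_{i\le k}(h_k-h_i)+o(n)\big)$ balls of radius $\e^{-h_kn}$. Let $\theta<q$, and let $b$ exceed the $k$th fraction in \eqref{beta}. Then the sum of the $b$th powers of these radii, over all $n$ and all heavy cells meeting $A$, has finite mean. So the points that lie in $\theta$-heavy cells for infinitely many $n$ form a set of dimension at most $\beta(\theta)$. Applying this along a sequence $\theta'\uparrow\theta$ and using \eqref{same}, we obtain
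\begin{equation}\label{upper}
\dim\{x:\limsup\ell_s(x)/s^2\ge\kappa\theta/2\}\le\beta(\theta)\qquad\text{a.s.}
\end{equation}

(2) \emph{A measure that charges the thick points.} Let $s_0$ be a large integer. By \eqref{mu},
\[
\int_{|x|>s_0}\P(L_{s_0}(x)\ge1)\,\d x\le\int_U\P(|X_\infty(t)|>s_0)\,\d t\le\e^{-cs_0^2}.
\]
Hence \eqref{seed1} provides a unit cube $A$ with $\int_A\P(L_{s_0}(x)\ge\kappa s_0/4)\,\d x\ge s_0^{-m-2}$. Apply Lemma \ref{tilt} to this cube, with $\gamma=\sqrt{2\theta}$ and $\zeta=\zeta_0$.

To decide whether a scale $u\ge s_0$ is bad, use $n=\lceil u\rceil$ and $\nu=1/2$. Choose $\delta$ so small that $\phi(\Gamma_u/L_u)\ge\sqrt\kappa/4$ whenever $u$ is not bad and $L_u\ge\sqrt n$. Put $a=\sqrt{\kappa s_0/4}$ and $b=\gamma\sqrt\kappa/16$. Let $\mathcal G$ be the event that
\begin{itemize}
\item $\sqrt{L_{s_0}}\ge a$ and $\zeta=\infty$;
\item the bad scales in $[s_0,\infty)$ have total length at most $1$;
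\item $Y_s\ge-a/4-b(s-s_0)$ for all $s\ge s_0$.
\end{itemize}
By Lemma \ref{tilt} and the exponential inequality, $\bQ(\mathcal G)\ge s_0^{-m-2}-C\exp(-cs_0^{1/3})$. We fix $s_0$ so large that this is positive.

We claim that on $\mathcal G$,
\begin{equation}\label{escape}
\sqrt{L_s}>a/2+b(s-s_0)\qquad\text{for all }s\ge s_0,
\end{equation}
provided $s_0$ is large enough. Suppose that $s$ is the first scale at which this fails. For $u\in[s_0,s]$ we then have $L_u\ge cu\ge\sqrt{\lceil u\rceil}$ and $\Gamma_u/(8L_u^{3/2})\le b$. So \eqref{sqrt} gives
\[
\sqrt{L_s}\ge a+4b(s-s_0-1)-b(s-s_0)-a/4-b(s-s_0)>a/2+b(s-s_0),
\]
which is a contradiction.

For every $\delta>0$, the bad scales have finite total length $\bQ$-a.s., and $Y_s/s\to0$. Since $\phi$ is continuous, $\phi(\kappa)=\sqrt\kappa/2$ and $\Gamma_u/L_u\le C$, it follows from \eqref{sqrt} and \eqref{escape} that $\sqrt{L_s}/s\to\gamma\sqrt\kappa/2$ a.s.\ on $\mathcal G$. By \eqref{same} and the definition of $\bQ$,
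\begin{equation}\label{charge}
\P\big(M\{x:\ell_s(x)/s^2\to\kappa\theta/2\}>0\big)>0 .
\end{equation}

(3) \emph{Energy.} Let $A'$ be a cube of side $\eps<1$. The set $\e^{uD}A'$ lies in a rotated box whose sides are $C\eps$ times the singular values of $\e^{uD}$. Since $\tilde p(y)\le C\e^{-c|y|^2}$,
\[
\pi_u(A')\le C\e^{-qu+o(u)}\prod_{i=1}^m\min\{1,\eps\e^{h_iu}\}.
\]
Take $\theta'\in(\theta,q)$. The logarithm of $\e^{-(q-\theta')u}\prod_i\min\{1,\eps\e^{h_iu}\}$ is concave and piecewise linear in $u\ge0$. Its maximum is attained at one of the points $u=h_k^{-1}\log(1/\eps)$ and equals $\beta(\theta')\log\eps$. Summing \eqref{var} over the dyadic subcubes $A'$ of $A$ of side $\eps$, we find
\[
\E\sum_{A'}M_s(A')^2\le\eps^m+C\eps^{\beta(\theta')}\le C\eps^{\beta(\theta')}
\]
uniformly in $s$. Therefore, for every $0<\beta'<\beta(\theta)$, the energies $\iint|x-y|^{-\beta'}M_s(\d x)M_s(\d y)$ have bounded means. By lower semicontinuity and Fatou's lemma, $M$ has finite $\beta'$-energy a.s. Frostman's theorem shows that a.s.\ $M$ vanishes on every set of dimension less than $\beta(\theta)$.

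(4) \emph{From positive probability to probability one.} Shift the first variable of $W$ by an integer $j\ge0$. The field built from the shifted noise is $\e^{jD}X_\infty(\e^{-jE}\,\cdot\,)$, up to an additive constant. The shift is ergodic. Hence almost surely the event in \eqref{charge} occurs for infinitely many $j$, and in particular for some $j$ with $\e^{-jE}U\subset U$.

By (A3), this rescaling preserves occupation densities, and enlarging the parameter set can only increase them. So almost surely there is a nonzero measure, carried by $\{x:\liminf\ell_s(x)/s^2\ge\kappa\theta/2\}$, that vanishes on sets of dimension less than $\beta(\theta)$. Since $\beta$ is strictly decreasing, \eqref{upper} shows that $\{x:\limsup\ell_s(x)/s^2>\kappa\theta/2\}$ is a countable union of such sets. The measure is thus carried by $\{x:\ell_s(x)/s^2\to\kappa\theta/2\}$, and this set has dimension at least $\beta(\theta)$.
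\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\theta>q$, then \eqref{heavy} and the Borel--Cantelli lemma show that, for each unit cube $A$, almost surely $\sup_AL_n<\kappa\theta n^2/2$ for all large $n$. The set $X_\infty(U)$ is bounded, so Lemma \ref{compare} gives the upper bound. The lower bound follows from Theorem \ref{T2}, because $\beta(\theta)>0$ for every $\theta<q$.
\end{proof}

\section{Covering the torus: Proof of Theorem \ref{T3}}

In this section $\Lambda=\Z^m$ and $A=[0,1]^m$. The function $L_s$ is now periodic. We first show that it starts out almost constant.

\begin{lem}\label{start}
We have $\E\sup_x|L_0(x)-\vol(U)|^2\le C\vol(U)$.
\end{lem}

\begin{proof}
By Poisson summation,
\[
\sup_x|L_0(x)-\vol(U)|\le\sum_{j\in\Z^m\setminus\{0\}}\e^{-2\pi^2j^*\Theta j}\Big|\int_U\e^{2\pi i\la j,X_0(t)\ra}\d t\Big| .
\]
The last integral has second moment at most $\vol(U)\int\exp(-2\pi^2j^*\Cov X_0(h)\,j)\,\d h$. The difference $\Cov X(h)-\Cov X_0(h)$ is bounded, so by \eqref{oss} and properness the smallest eigenvalue of $\Cov X_0(h)$ is at least $c|h|^c$ for large $h$. The second moment is therefore at most $C\vol(U)$, uniformly in $j\ne0$.
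\end{proof}

Proposition \ref{key} says nothing when $L$ is very small. The next lemma covers the remaining step, from a point of low density to a point that is not covered. Let $U^-$ be the cube concentric with $U$ whose side is shorter by $2$, assumed nonempty, and put $n'=n+2n^{3/4}$.

\begin{lem}\label{hole}
For all large $n$,
\[
\P\Big(\inf_xL_n(x)<n^{1/4}\ \text{ and }\ X_\infty(U^-)+\e^{-n'D}B+\Z^m=\R^m\Big)\le Cn^{-1/4}.
\]
\end{lem}

\begin{proof}
Put $w=\sqrt n$. For a large constant $b$, let $u_j=n+j(b+1)w$ and $s_j=u_j+bw$. We use the indices $0\le j<j_n$, where $j_n=\lfloor n^{1/4}/(b+1)\rfloor$, so that $s_j\le n+n^{3/4}$. Let $\Omega_2$ be the event that the first and third bounds in \eqref{apriori} hold at the scales $u_0,\dots,u_{j_n}$ and $n'$, and that $\sup_xL_n(x)\le2n^3$. By Lemma \ref{crude}, property (S) and a union bound over $\e^{Cn}$ points, $\P(\Omega_2^c)\le\e^{-cn^2}$.

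(i) \emph{Most parameter values are mapped to points of high density.} For $t\in U^-$ let
\[
V_j(t)=\int_{\e^{wE}[-1,1]^d}p\big(\xi_{s_j}(\e^{s_jE}t+h)-\xi_{s_j}(\e^{s_jE}t)-R_{s_j}(\e^{s_jE}t)\big)\,\d h .
\]
By \eqref{L}, $L_{s_j}(X_\infty(t))\ge V_j(t)$. By \eqref{stat} and \eqref{seed2}, $\P(V_j(t)\ge\kappa w/4)\ge c$.

Define $V_j'(t)$ in the same way, but keeping only the noise from the scales in $[u_j,u_{j+1}]$. On $\Omega_2$, the scales below $u_j$ contribute at most $Cn\e^{-cbw}|h|$ to the argument of $p$, by \eqref{norms}. The scales above $u_{j+1}$ contribute at most $Cn\e^{-cw}$. Since $|h|\le\e^{Cw}$, we can fix $b$ so that the total is at most $n^{-2}$. By (S), on $\Omega_2$ we then have $V_j\le2V_j'+1$ and $V_j'\le2V_j+1$. In particular, $\P(V_j'(t)\ge\kappa w/10)\ge c$.

Call $t$ \emph{idle} if $V'_j(t)<\kappa w/10$ for all $j<j_n$. The variables $V_j'(t)$ are independent of each other and of $\F_n$. Hence
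\begin{equation}\label{idle}
\P(t\text{ is idle}\mid\F_n)\le\exp(-cn^{1/4}).
\end{equation}
On $\Omega_2$, every $t\in U^-$ that is not idle satisfies $\max_jL_{s_j}(X_\infty(t))\ge\kappa w/21$.

(ii) \emph{Points of high density fill little of a ball of low density.} On the event $\{\inf L_n<n^{1/4}\}$, choose an $\F_n$-measurable point $x$ with $L_n(x)<n^{1/4}$. We work on this event, and put
\[
A_0=\{y:|\e^{nD}(y-x)|\le n^{-2}\},\qquad A_1=\Big\{y\in A_0:\sup_{s\ge n}L_s(y)\ge\kappa w/50\Big\}.
\]
By (S), $L_n\le2n^{1/4}$ on $A_0$. Doob's maximal inequality gives
\begin{equation}\label{A1}
\E[\vol(A_1)\mid\F_n]\le Cn^{-1/4}\vol(A_0).
\end{equation}

(iii) \emph{The idle values cover little.} Choose a finite set $\mathcal T\subset U^-$ such that $\e^{n'E}\mathcal T$ is a maximal $1$-separated subset of $\e^{n'E}U^-$. On $\Omega_2$,
\[
X_\infty(U^-)+\e^{-n'D}B\subset\bigcup_{t\in\mathcal T}S_t,\qquad S_t=\{y:|\e^{n'D}(y-X_\infty(t))|\le4n\}.
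\]
If $t$ is not idle, then (i) and (S) show that $(S_t+\Z^m)\cap A_0\subset A_1$ on $\Omega_2$, because $n'-s_j\ge n^{3/4}$.

Put $\Delta(t)=\min_z|\e^{nD}(X_n(t)-x-z)|$, and call $t\in\mathcal T$ \emph{relevant} if $\Delta(t)\le2n$. This is an $\F_n$-measurable property. On $\Omega_2$, the set $S_t+\Z^m$ can meet $A_0$ only if $t$ is relevant. Moreover, on $\Omega_2$ the relevant points have disjoint neighborhoods in $U$, each of volume $c\e^{-qn'}$, on which $\Delta\le3n$. By \eqref{L},
\[
\vol\{t\in U:\Delta(t)\le3n\}\le C\int_{|\e^{nD}(y-x)|\le3n+1}L_n(y)\,\d y\le Cn^{m+3}\e^{-qn}\qquad\text{on }\Omega_2 .
\]
So $\Omega_2$ is contained in the $\F_n$-measurable event that there are at most $Cn^{m+3}\e^{q(n'-n)}$ relevant points.

Let $A_2$ be the part of $A_0$ covered by the sets $S_t+\Z^m$ with $t$ relevant and idle. Each of these sets covers a volume at most $\vol(S_t)=Cn^m\e^{-qn'}$ of $A_0$. On the event just described, \eqref{idle} gives
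\begin{equation}\label{A2}
\E[\vol(A_2)\mid\F_n]\le Cn^{2m+3}\e^{-qn}\exp(-cn^{1/4})\le n^{-1}\vol(A_0).
\end{equation}
If $\Omega_2$ occurs and the torus is covered, then $A_0=A_1\cup A_2$. The lemma now follows from \eqref{A1}, \eqref{A2} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(1) \emph{The upper bound.} Let $\alpha>\kappa q/2$ and $U=[0,(\alpha n^2)^{1/d}]^d$. Choose $\delta>0$ such that $b=\sqrt\alpha-3\delta$ satisfies $b>\sqrt{\kappa q/2}$. By Lemma \ref{start}, $\inf\sqrt{L_0}\ge(\sqrt\alpha-\delta)n$ except with probability $Cn^{-2}$.

Apply Lemma \ref{LD} to one point in each of the $\e^{qn+o(n)}$ cells of Section 4 that meet $A$. Since $2b^2/\kappa>q$, a union bound and (S) show that $\inf\sqrt{L_n}\ge\delta n$ except with probability $Cn^{-2}$. By Lemma \ref{compare}, with the same bound on the exceptional probability, $\ell_s(x)>0$ for all $x$ and all $s\in I_n$. This implies $\cC(\e^{-s})\le\alpha n^2$ for $s\in I_n$. By the Borel--Cantelli lemma, $\limsup\cC(r)/\log^2r\le\alpha$ a.s.

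(2) \emph{The lower bound.} Let $0<\alpha<\kappa q/2$, and take $U$ such that $U^-=[0,(\alpha n^2)^{1/d}]^d$. Then $\vol(U)\sim\alpha n^2$. Choose $\theta\in(2\alpha/\kappa,q)$ and a small $\delta>0$. Apply Lemma \ref{tilt} with
\[
\gamma=-\sqrt{2\theta},\qquad s_0=\delta n,\qquad\zeta=\zeta_0\wedge\zeta_1,\qquad\zeta_1=\inf\{s\ge s_0:L_s\le n^{1/8}\}.
\]
Define bad scales with this $\delta$ and with $\nu=1/8$. The measures $\bQ$ and $\d x\,\d\P$ agree up to scale $s_0$. By Lemmas \ref{start}, \ref{LD} and \ref{tilt}, the following hold except with $\bQ$-probability $Cn^{-2}$:
\begin{itemize}
\item $\sqrt{L_{s_0}}\le(\sqrt\alpha+\delta)n$ and $Y_n\le\delta n$;
\item the bad scales in $[s_0,n]$ have total length at most $1$;
\item the event $\{\zeta=\zeta_0<\infty\}$ does not occur.
\end{itemize}
Suppose that these hold and that $\zeta>n$. Then $|\Gamma_u/L_u-\kappa|\le2\delta$ at every scale $u\in[s_0,n]$ that is not bad. So \eqref{sqrt} gives
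\[
\sqrt{L_n}\le(\sqrt\alpha+2\delta)n-\big(\sqrt{\kappa\theta/2}-C\delta\big)\big((1-\delta)n-1\big).
\]
For small $\delta$ and large $n$ the right side is negative, which is impossible. Hence $\bQ(\zeta=\zeta_1\le n)\ge1-Cn^{-2}$. After time $\zeta$, $L$ is a positive $\bQ$-martingale, so Markov's inequality yields
\[
\E\,M\{x:L_n(x)\ge n^{1/4}\}=\bQ(L_n\ge n^{1/4})\le Cn^{-1/8}.
\]
By Lemma \ref{tilt}(i), $\P(M(A)<1/2)\le C\e^{-cn}$. It follows that $\P(\inf L_n\ge n^{1/4})\le Cn^{-1/8}$. Combining this with Lemma \ref{hole}, we obtain
\[
\P\big(\cC(\e^{-n'})<\alpha n^2\big)\le Cn^{-1/8}.
\]
These probabilities are summable along $n=k^9$, $k\ge1$, and the ratio of consecutive terms of this sequence tends to $1$. By \eqref{norms}, $\e^{-sD}B\subset\e^{-n'D}B$ for $s\ge n'+C$, and hence $\cC(\e^{-s})\ge\cC(\e^{-n'})$ for these $s$. Thus $\liminf\cC(r)/\log^2r\ge\alpha$ a.s. The proof is complete.
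\end{proof}

The results above identify leading terms only. For planar Brownian motion, the second-order term of the cover time is known \cite{BK}, and so is a multiplicative chaos built from the exponential of the square root of local time \cite{Jego}. It is natural to expect both to extend to the present class. A proof would need a rate of convergence in Proposition \ref{key}, and presumably some smoothness of $f$. The stable fields of \cite{LX} with $\alpha<2$ are not covered by our arguments.

\end{document}
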